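# Instability of Stokes waves of arbitrary amplitude and of near-extreme solitary waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all but finitely many waves on the global branch of deep-water Stokes waves are linearly unstable. We also prove that every Stokes wave, in any depth, and every solitary gravity wave is unstable to two-dimensional perturbations when it is close enough to the extreme wave. The number of real unstable eigenvalues tends to infinity as the crest approaches stagnation. In deep water it grows at least at the rate predicted by the asymptotics of Longuet-Higgins and Fox. The proofs use no numerical input and no hypothesis about secondary bifurcations.

## 1. Introduction

### 1.1 Steady waves

We consider irrotational gravity waves of two kinds. For *Stokes waves*, $\mathbb X=\mathbb R/2\pi\mathbb Z$ and $0<h\le\infty$. For *solitary waves*, $\mathbb X=\mathbb R$ and $h<\infty$.

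In the moving frame, the fluid is the image of the strip $-h<v<0$ under a conformal map $z(w)=x+iy$, $w=u+iv$. The complex potential is $cw$, with $c>0$. The derivative $z'$ is smooth up to the boundary and bounded away from $0$ and $\infty$. The bed is horizontal, and if $h=\infty$ then $z'\to1$ as $v\to-\infty$.

For Stokes waves, $z-w$ is $2\pi$-periodic. For solitary waves, $c^2>gh$ and the surface trace of $z'-1$ lies in $H^\infty=\bigcap_jH^j$.

On the surface $v=0$ write $c/z'=qe^{i\theta}$. Thus $q$ is the fluid speed and $\theta$ is the downward slope angle. Bernoulli's law says that $q^2+2gy$ is constant there. Throughout, $q$ is even, $\theta$ is odd, and

$$0<\theta\le\pi/4\quad\text{for }0<u<\pi\quad(\text{for all }u>0\text{ in the solitary case}).$$

Closeness to the extreme wave is measured by

$$\mu=\frac{3gc\,\ell}{q(0)^3},$$

where $\ell=\min(h,\pi)$ for Stokes waves and $\ell=h$ for solitary waves. The classical continua of Stokes and solitary waves have these properties and contain waves with arbitrarily large $\mu$ [AT, BDT]. The slope bound is due to Amick [A], who proved $\theta<31.15^\circ$.

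In deep water we use the following theorem of Buffoni, Dancer and Toland [BDT; BT, Chapters 9–11].

**The global branch.** *There is a continuous curve $s\mapsto(\mu,\theta)\in\mathbb R\times C(\mathbb X)$, $s>0$, of deep-water Stokes waves. For small $s$ it is the analytic curve of small waves bifurcating from the flat state. Near each $s>0$ it becomes real-analytic after a homeomorphic change of parameter. Finally, $\mu(s)\to\infty$ as $s\to\infty$.*

### 1.2 Growing modes

Perturb the potential by $\Phi$ and displace the surface normally by $\nu$. Both are multiplied by $e^{\lambda t}\cos kx_\perp$, where $x_\perp$ is the coordinate along the crests. With $\sigma$ denoting arclength, the linearized surface conditions are

$$\lambda\nu+(q\nu)_\sigma=\partial_n\Phi,\qquad \lambda\Phi+q\Phi_\sigma+a\nu=0 .$$

Here $a=g\cos\theta-q^2\theta_\sigma$ is the inward normal derivative of the steady pressure.

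Put $\psi=q\nu$ and $\phi=\Phi|_{v=0}$. Since $\partial_\sigma=(q/c)\partial_u$, the system becomes

$$B_\lambda\psi=G_k\phi,\qquad B_\lambda\phi=-\rho\psi, \tag{1}$$

where

$$B_\lambda=\partial_u+\lambda W,\qquad W=\frac c{q^2},\qquad \rho=\frac{ca}{q^3}=\frac{gc\cos\theta}{q^3}-\theta'.$$

The operator $G_k\phi=\Phi_v|_{v=0}$ is the Dirichlet–Neumann map for $\Delta\Phi=k^2|z'|^2\Phi$. The bottom condition is $\Phi_v=0$ on the bed, or finite energy if $h=\infty$. In particular $G_0=D\tanh(hD)$, where $D=-i\partial_u$.

A *growing mode* is a nonzero solution $(\psi,\phi)\in H^\infty(\mathbb X)^2$ of (1) with real $\lambda>0$ and $k\ge0$. A wave with a growing mode is *linearly unstable*.

Let $N$ be the sum, over $\lambda>0$, of the dimensions of the spaces of such solutions with $k=0$. For Stokes waves, $N$ counts the real superharmonic instabilities.

Let $\mathcal N=D\coth(hD)$. When $h=\infty$, both $\mathcal N$ and $G_0$ mean $|D|$. The *Morse index* $m$ is the maximal dimension of a subspace of $H^{1/2}(\mathbb X)$ on which Plotnikov's form

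$$Q(\psi)=\langle\mathcal N\psi,\psi\rangle-\int\rho\psi^2\,du$$

is negative definite.

### 1.3 Results

**Theorem 1.** *Consider the global branch of deep-water Stokes waves.*

*(a) For every $S<\infty$, all but finitely many of the waves with $0<s\le S$ have a growing mode with $k>0$.*

*(b) All but finitely many waves on the whole branch are linearly unstable.*

**Theorem 2.**

*(a) Every Stokes wave satisfies $N\ge m-2$. Every solitary wave satisfies $N\ge m-1$.*

*(b) In both cases $m\ge\lfloor\frac1{15}\log(\mu/5)\rfloor$. Hence every wave with $\mu$ above an absolute constant is linearly unstable, and $N\to\infty$ as $\mu\to\infty$.*

*(c) For deep-water Stokes waves,*

$$\liminf_{\mu\to\infty}\frac N{\log\mu}\ge\frac{\kappa_0}{\pi},$$

*where $\kappa_0\approx0.714$ is the positive root of $\kappa\tanh(\pi\kappa/2)=1/\sqrt3$.*

These are results on linear instability. We do not prove that the finite exceptional set in Theorem 1 is empty, and we give no upper bound for $N$.

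### 1.4 Previous results

*Small amplitude.* Benjamin–Feir instability was proved by Bridges–Mielke [BM], Nguyen–Strauss [NS] and Berti–Maspero–Ventura [BMV]. High-frequency instabilities are treated in [HY, BCMV]. Transverse instability was proved by Creedon–Nguyen–Strauss [CNS] and Jiao–Rodrigues–Sun–Yang [JRSY]. Berti–Maspero–Radakovic [BMR] described the three-dimensional spectrum near the McLean resonances.

All these theorems require sufficiently small amplitude. At finite amplitude the evidence is numerical; see for example McLean [M]. To my knowledge, Theorem 1 is the first instability theorem that covers the global branch.

*Steep Stokes waves.* Superharmonic instability was found numerically by Tanaka [T], and studied formally and numerically in [Sa, LT]. Longuet-Higgins and Fox [LF] formally predict about $(\kappa_0/\pi)\log\mu$ extrema of the energy. Each is expected to create an unstable eigenvalue, and it is conjectured that infinitely many such instabilities occur [DDS, DP].

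Dyachenko and Pelinovsky [DP] proved, under a kernel assumption, that the multiplicity of the zero eigenvalue jumps exactly at critical points of the energy. The direction of the bifurcation is determined numerically; see also [DMP]. Theorem 2 proves that the number of instabilities is unbounded, with at least the predicted rate. It does not address the oscillation of the energy.

*Solitary waves.* Lin [L] proved instability on a sequence of parameter intervals approaching the highest wave. He assumes that the branch has no secondary bifurcation. Theorem 2 removes this hypothesis, covers all near-extreme waves, and gives arbitrarily many growing modes.

*The Morse index.* Its divergence is due to Plotnikov [P] and to [BDT]. Shargorodsky [Sh] proved a lower bound of order $(\log\mu)^{1/3}$ in deep water. Those results concern only the steady problem.

### 1.5 Method

The strategy resembles Johnson's work on the Zakharov–Kuznetsov equation [J], which motivates our study of transverse perturbations. He combines two tests. The first compares the sign of an Evans function near $\lambda=0$ and near $\lambda=\infty$. The second uses the transverse wavenumber to move a zero co-periodic eigenvalue onto the real axis. Together they cover whole families of waves.

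Both tests have analogues here. Reflection symmetry lets us replace the sign in the first by an integer-valued signature (Section 3). We apply an analogue of the second at a nonzero wavenumber. Since Stokes waves are not explicit, we verify its hypothesis for small waves (Section 6) and propagate it by analytic continuation (Section 5).

## 2. The steady operator

Differentiating Bernoulli's law gives $q^2q'=gc\sin\theta$. Therefore

$$I(u):=\frac{q^3}{3gc}=\frac\ell\mu+\int_0^u\sin\theta,\qquad \rho=\frac{\cos\theta}{3I}-\theta'. \tag{2}$$

Let $\Omega=\mathbb X\times(-h,0)$. Then $\langle\mathcal N\psi,\psi\rangle$ is the least Dirichlet integral over $\Omega$ among extensions of $\psi$ that vanish on the bed, if there is one.

**Lemma 3.** *On odd functions $Q\ge0$, with equality exactly on the multiples of $\psi_0=q\sin\theta$.*

*Proof.* The function $c/z'$ is holomorphic, and it is real on the bed or at infinite depth. By the Cauchy–Riemann equations,

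$$\mathcal N\psi_0=(q\cos\theta)'=\rho\psi_0 .$$

The spectrum of $\mathcal N-\rho$ in $(-\infty,0]$ is discrete. In the solitary case this holds because the essential spectrum starts at $1/h-g/c^2>0$. Hence the bottom of the spectrum on odd functions is an eigenvalue $e_1\le0$.

Let $\psi$ be any corresponding real eigenfunction, with harmonic extension $\Psi$. On the half-cell $0<u<\pi$ (or $u>0$), replace $\Psi$ by $|\Psi|$ and extend oddly. This preserves the Dirichlet integral and the surface integrals. By minimality, $|\Psi|$ is harmonic in the half-cell. By the strong maximum principle, $\Psi$ has one sign there.

Since $\psi_0>0$ on the top of the half-cell, $\psi$ is not orthogonal to $\psi_0$. It follows that $e_1=0$ and that its eigenspace is spanned by $\psi_0$. ∎

In deep water we also need

$$\rho>0. \tag{3}$$

Indeed, the pressure $-\frac12|c/z'|^2-gy$ is superharmonic, constant on the surface, and tends to $+\infty$ at depth. Hopf's lemma gives $a>0$.

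## 3. Counting real eigenvalues

The next lemma is similar in spirit to the bounds of Grillakis and Jones [GJ] for standing waves.

**Lemma 4.** *Let $X$ be a separable real Hilbert space, and $R$ a self-adjoint involution with eigenspaces $X_\pm$. Let $A_\lambda$, $\lambda\in[0,\infty]$, be a strongly continuous family of bounded operators. Assume:*

1. *$RA_\lambda$ is self-adjoint, $A_\infty=\mathrm{Id}$, and $A_0$ commutes with $R$.*
2. *$\liminf(A_{\lambda_j}f_j,f_j)>0$ whenever $\|f_j\|=1$, $f_j\rightharpoonup0$, and $\lambda_j$ converges in $[0,\infty]$.*
3. *$A_0$ is negative definite on an $n$-dimensional subspace of $X_+$. On $X_-$ it is nonnegative with a one-dimensional kernel.*

*Then $\sum_{0<\lambda<\infty}\dim\ker A_\lambda\ge n-1$.*

*Proof.* Take increasing finite-dimensional $R$-invariant subspaces $F_j$ with dense union. For some $F=F_j$ and some $\delta>0$,

$$(A_\lambda y,y)\ge\delta\|y\|^2\qquad\text{for all }y\in Y=F^\perp\text{ and all }\lambda .$$

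Otherwise there are unit vectors $f_j\perp F_j$ with $(A_{\lambda_j}f_j,f_j)<1/j$, and a subsequence contradicts hypothesis 2.

By Lax–Milgram, the block $A^{YY}_\lambda$ has an inverse of norm at most $1/\delta$. This inverse is therefore strongly continuous. So the Schur complement

$$S_\lambda=A_\lambda^{FF}-A_\lambda^{FY}(A_\lambda^{YY})^{-1}A_\lambda^{YF}$$

is a continuous matrix function on $[0,\infty]$, and $\dim\ker S_\lambda=\dim\ker A_\lambda$. The matrix $RS_\lambda$ is symmetric, being the Schur complement of $RA_\lambda$.

Let $d=\dim(F\cap X_-)$. The matrix $RS_\infty=R|_F$ has $d$ negative eigenvalues, and the others are positive.

The self-adjoint operator $A_0$ is congruent to $S_0\oplus A_0^{YY}$ by a map commuting with $R$. Hence $S_0$ has at least $n$ negative eigenvalues on $F\cap X_+$, and exactly $d-1$ positive eigenvalues on $F\cap X_-$. Thus $RS_0$ has at least $n+d-1$ negative eigenvalues.

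Order the eigenvalues of $RS_\lambda$ increasingly. Those numbered $d+1,\dots,d+n-1$ are negative at $0$ and positive at $\infty$. Each vanishes at some $\lambda\in(0,\infty)$. ∎

### Proof of Theorem 2(a)

Let $X=H^{1/2}(\mathbb R)$ for solitary waves. For Stokes waves, let $X$ be the mean-zero subspace of $H^{1/2}(\mathbb X)$. Use the inner product $(f,\chi)=\langle\mathcal Nf,\chi\rangle$, and put $Rf(u)=f(-u)$.

Introduce the travel time $\tau=\int_0^uW$. This is an odd bi-Lipschitz change of variable, so it preserves $H^{1/2}$. We have $B_\lambda=W(\partial_\tau+\lambda)$. For $0<\lambda<\infty$ set

$$E_\lambda=B_\lambda^{-1}\partial_u=(\partial_\tau+\lambda)^{-1}\partial_\tau .$$

Put $E_\infty=0$ and $E_0=\mathrm{Id}-\Pi$. Here $\Pi$ is the mean with respect to $d\tau$ for Stokes waves, and $\Pi=0$ for solitary waves.

The $E_\lambda$ are Fourier multipliers in $\tau$ with symbols of modulus at most one. Their adjoints in $L^2(d\tau)$ are $E_\lambda^\dagger=RE_\lambda R$. By dominated convergence, both families are strongly continuous on $[0,\infty]$.

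Define $A_\lambda$ by

$$(A_\lambda f,\chi)=\langle\mathcal Nf,\chi\rangle-\int\rho\,(E_\lambda f)(E_\lambda^\dagger\chi)\,du . \tag{4}$$

This is a version of Lin's dispersion operator [L]. It is strongly continuous, because $E_\lambda(\rho/W)E_\lambda$ is strongly continuous on $L^2$.

*Kernel elements give growing modes.* Suppose $A_\lambda f=0$ with $0<\lambda<\infty$. Put $\psi=E_\lambda f$ and $\phi=-B_\lambda^{-1}(\rho\psi)$. Integration by parts turns (4) into

$$\langle\mathcal Nf+\phi',\chi\rangle=0\qquad(\chi\in X).$$

Hence $\mathcal Nf=-\phi'$; in the periodic case both sides have mean zero. Since $G_0\mathcal N=-\partial_u^2$, we obtain $G_0\phi=f'=B_\lambda\psi$. So (1) holds.

If $f\in H^j$, then $\psi\in H^j$, $\phi\in H^{j+1}$ and $f\in H^{j+1}$. Thus the solution lies in $H^\infty$. The map $f\mapsto\psi$ is injective because $f'=B_\lambda\psi$.

*Hypothesis 1.* We have

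$$(A_\lambda f,R\chi)=\langle\mathcal Nf,R\chi\rangle-\int\rho\,(E_\lambda f)(RE_\lambda\chi)\,du .$$

This is symmetric in $f$ and $\chi$ because $\rho$ is even. The other two assertions follow from the definitions of $E_0$ and $E_\infty$.

*Hypothesis 2.* The sequences $f_j$, $E_{\lambda_j}f_j$ and $E^\dagger_{\lambda_j}f_j$ are bounded in $H^{1/2}$. They tend weakly to zero, by strong continuity of the adjoints. Hence they tend to zero in $L^2_{\rm loc}$. For Stokes waves, the integral in (4) therefore tends to zero.

For solitary waves, $\rho/W\to g/c$ and $W\to1/c$ at infinity. The absolute value of the integral is then at most

$$\frac gc\int f_j^2\,d\tau+o(1)=\frac g{c^2}\int f_j^2\,du+o(1)\le\frac{gh}{c^2}+o(1),$$

since $\mathcal N\ge1/h$. This suffices because $gh<c^2$.

*Hypothesis 3.* For odd $f$ we have $(A_0f,f)=Q(f)$, so Lemma 3 applies. That lemma also shows that $Q$ is negative definite on an $m$-dimensional space of even functions. For solitary waves we may thus take $n=m$.

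For Stokes waves, restrict this space by the single condition $\Pi\psi=0$, and put $f=\psi-\frac1{2\pi}\int\psi\,du$. Then $E_0f=\psi$ and $(A_0f,f)\le Q(\psi)$. So we may take $n=m-1$.

Lemma 4 now gives the result. ∎

## 4. The Morse index near the extreme wave

**Lemma 5.** *Let $0<r_1<r_2\le\ell$. Suppose that on $[r_1,r_2]$ we have $u\cos\theta/(3I)\ge\beta$ and $\max\theta-\min\theta\le\omega$. If $\kappa>0$ and*

$$\kappa\tanh(\pi\kappa/2)+\omega\kappa<\beta,$$

*then $m\ge\lfloor\frac\kappa\pi\log(r_2/r_1)\rfloor$.*

*Proof.* Let $f$ lie in the span of the first $\lfloor\frac\kappa\pi\log(r_2/r_1)\rfloor$ Dirichlet sine functions on $[\log r_1,\log r_2]$, extended by zero. Then $\|f'\|_2\le\kappa\|f\|_2$.

Use polar coordinates $(r,\alpha)$ about $w=0$, with $\alpha$ measured from the downward vertical. Set

$$\Psi=f(\log r)H(\alpha),\qquad H(\alpha)=\frac{\cosh\kappa\alpha}{\cosh(\pi\kappa/2)} .$$

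Its trace $\psi(u)=f(\log|u|)$ satisfies

$$\langle\mathcal N\psi,\psi\rangle\le\|f\|_2^2\int_{-\pi/2}^{\pi/2}(\kappa^2H^2+H'^2)\,d\alpha=2\kappa\tanh(\pi\kappa/2)\|f\|_2^2 .$$

Let $\bar\theta$ be the midpoint of the range of $\theta$ on $[r_1,r_2]$. By (2) and integration by parts,

$$\int\rho\psi^2\ge2\beta\|f\|_2^2+4\int(\theta(e^\xi)-\bar\theta)f(\xi)f'(\xi)\,d\xi\ge2(\beta-\omega\kappa)\|f\|_2^2 .$$

Thus $Q(\psi)<0$ for $f\ne0$. ∎

### Proof of Theorem 2(b)

We may assume $\mu>5$. Take $r_1=5I(0)$ and $r_2=\ell$. Since $0\le\theta\le\pi/4$, on this interval

$$\frac{u\cos\theta}{3I}\ge\frac u{3(\sqrt2\,I(0)+u)}>\frac14 .$$

Apply Lemma 5 with $\beta=1/4$, $\omega=\pi/4$ and $\kappa=\pi/15$. Its condition holds because $\pi\kappa^2/2+\pi\kappa/4<0.24$. ∎

### Proof of Theorem 2(c)

Put $\mathcal K_0(u,y)=\log\left|\frac{u+y}{u-y}\right|$. We use the following theorem of Amick, Fraenkel and Toland [AFT]: the only solution of

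$$\Theta(u)=\frac1{3\pi}\int_0^\infty\mathcal K_0(u,y)\frac{\sin\Theta(y)}{\int_0^y\sin\Theta}\,dy\qquad(u>0) \tag{5}$$

with $\inf\Theta>0$ and $\sup\Theta\le\pi/3$ is $\Theta\equiv\pi/6$.

In deep water, $|D|\theta=(\log q)'=\sin\theta/(3I)$. Inverting $|D|$ gives Nekrasov's equation

$$\theta(u)=\frac1{3\pi}\int_0^\pi\mathcal K(u,y)\frac{\sin\theta(y)}{I(y)}\,dy,\qquad
\mathcal K=\log\left|\frac{\tan\frac u2+\tan\frac y2}{\tan\frac u2-\tan\frac y2}\right| . \tag{6}$$

We have $0\le\mathcal K\le\mathcal K_0$. Also $\mathcal K\ge\min(u/y,y/u)$ for $u,y\le1$.

For $r\le1$, let $\theta_*>0$ be the minimum of $\theta$ on $[r/2,r]$. Evaluating (6) at a minimum point gives $\theta_*\ge r\sin\theta_*/(12\pi I(r))$. Since $I$ increases, there is an absolute constant $c_1>0$ with

$$I(r)\ge c_1r\qquad(0<r\le\pi). \tag{7}$$

Take any sequence of waves and radii with $r_j\to0$ and $I_j(0)/r_j\to0$. Then

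$$\theta_j(r_ju)=\frac1{3\pi}\int_0^{\pi/r_j}\mathcal K(r_ju,r_jy)\,d_j(y)\frac{dy}y,\qquad
d_j(y)=\frac{r_jy\sin\theta_j(r_jy)}{I_j(r_jy)}\le\frac1{c_1}.$$

Extend the kernels and the $d_j$ by zero. For each $u>0$, the kernels converge to $\mathcal K_0(u,\cdot)$ in $L^1(dy/y)$. Along a subsequence, $d_j$ converges weak-$*$ in $L^\infty$. Hence $\theta_j(r_ju)$ converges pointwise to some $\Theta(u)\in[0,\pi/4]$.

By dominated convergence and (7),

$$I_j(r_ju)/r_j\to\int_0^u\sin\Theta\ge c_1u,$$

and $\Theta$ solves (5). Using $\mathcal K_0\ge2y/u$ for $y<u$, and $\int_0^y\sin\Theta\le y$, we get

$$\Theta(u)\ge\frac2{3\pi u}\int_0^u\sin\Theta\ge\frac{2c_1}{3\pi}.$$

So $\Theta\equiv\pi/6$. In particular $\theta_j(r_j)\to\pi/6$ and $I_j(r_j)/r_j\to1/2$.

The sequence was arbitrary. Hence for each $\eta>0$ there is an $M$ such that every deep-water wave satisfies

$$|\theta-\pi/6|\le\eta,\qquad \frac{u\cos\theta}{3I}\ge\frac1{\sqrt3}-\eta\qquad\text{for }MI(0)\le u\le 1/M .$$

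Given $\kappa<\kappa_0$, choose $\eta$ small. Lemma 5 gives $m\ge\frac\kappa\pi\log\mu-C_\kappa$, and part (a) completes the proof. ∎

## 5. Transverse perturbations

From now on $h=\infty$ and $k>0$. Put $J=|z'|^2$, and let $J_\pm>0$ be its supremum and infimum on $\Omega$. Then

$$\langle G_k\phi,\phi\rangle=\min_{\Phi|_{v=0}=\phi}\iint_\Omega\left(|\nabla\Phi|^2+k^2J\Phi^2\right).$$

Consequently, as quadratic forms,

$$\sqrt{D^2+k^2J_-}\le G_k\le\sqrt{D^2+k^2J_+}. \tag{8}$$

So $G_k:H^{1/2}\to H^{-1/2}$ is invertible, and (1) is equivalent to

$$-B_\lambda G_k^{-1}B_\lambda\psi-\rho\psi=0. \tag{9}$$

At $\lambda=0$ the operator in (9) is

$$L_k=-\partial_uG_k^{-1}\partial_u-\rho:\ H^{1/2}\to H^{-1/2}.$$

It is symmetric and preserves parity. By (8) it is a compact perturbation of a coercive operator, and so is Fredholm of index zero.

Given $\psi$, let $\Phi\in H^1(\Omega)$ solve $\Delta\Phi=k^2J\Phi$ with $\Phi_v=\psi'$ on the surface. The weak form of this problem shows that $L_k$ depends analytically on $(k^2J,\rho)\in L^\infty(\Omega)\times C(\mathbb X)$. Its first variation is

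$$\langle\delta L\,\psi,\psi\rangle=-\iint\delta(k^2J)\,\Phi^2-\int\delta\rho\,\psi^2. \tag{10}$$

Nonzero constants are not in $\ker L_k$, by (3). Therefore

$$\partial_kL_k\ \text{is negative definite on }\ker L_k . \tag{11}$$

The next argument follows Rousset and Tzvetkov [RT].

**Lemma 6.** *If $\dim\ker L_{k_0}=1$ for some $k_0>0$, the wave has a growing mode with $k>0$.*

*Proof.* Let $\psi_*$ span the kernel. Substitute $\psi=\psi_*+\chi$ in (9), with $\chi\perp\psi_*$. At $(\lambda,\chi,k)=(0,0,k_0)$, the derivative in $(\chi,k)$ is

$$(\dot\chi,\dot k)\mapsto L_{k_0}\dot\chi+\dot k\,(\partial_kL)\psi_* .$$

By (11) this is an isomorphism. The implicit function theorem gives, for each small $\lambda>0$, a nonzero solution with $k$ near $k_0$. It is smooth by bootstrapping in (1). ∎

Call a wave *good* if, for some $k>0$, the kernel of $L_k$ is one-dimensional and spanned by an odd function.

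An *analytic family* is a family of waves for which $p\mapsto(J,\rho)$ is real-analytic on an open interval. The local parametrizations of the global branch are analytic families. Indeed, iterating $\theta=|D|^{-1}(\sin\theta/3I)$ gives analyticity of $\theta$ in every $H^j$. Then $\rho$ is given by (2), and $\log z'$ is a linear function of $\theta$.

**Lemma 7.** *Fix an analytic family, a parity, and a point $(k_0,p_0)$ with $k_0>0$. Let $d$ be the dimension of $\ker L_{k_0,p_0}$ in that parity. There are real-analytic functions $k_1(p),\dots,k_d(p)$, equal to $k_0$ at $p_0$, such that near $(k_0,p_0)$ the kernel in that parity has dimension $\#\{i:k_i(p)=k\}$. The family is allowed to contain the flat state.*

*Proof.* Take the Schur complement onto the kernel. This gives an analytic symmetric $d\times d$ matrix $S(k,p)$ with $S(k_0,p_0)=0$. By (11), $\partial_kS<0$ nearby. For $p$ near $p_0$, each ordered eigenvalue therefore vanishes at exactly one $k$ near $k_0$. So $\sum_k\dim\ker S(k,p)=d$.

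By Weierstrass preparation, $\det S$ is a nonvanishing factor times a monic polynomial of degree $d$ in $k$. Each root has multiplicity at least $\dim\ker S(k,p)$. Hence equality holds and all roots are real.

Rellich's theorem [R] states that a monic polynomial with only real roots, whose coefficients are analytic in one real parameter, has analytic roots. This proves the lemma. ∎

**Proposition 8.** *Suppose an analytic family of non-flat waves, parametrized by an open interval $\mathcal P$, contains a good wave. Then the parameters of the waves that are not good have no accumulation point in $\mathcal P$.*

*Proof.* Let $p_0$ be good. Lemma 7 gives an analytic function $k(p)>0$ near $p_0$ such that $L(p):=L_{k(p),p}$ has an odd kernel element, and $\dim\ker L(p_0)=1$. We first continue this function to all of $\mathcal P$. Constants below are uniform on compact subintervals of $\mathcal P$.

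*Step 1: $k(p)$ stays away from zero.* By (8), for every $k>0$,

$$\langle L_k\psi_0,\psi_0\rangle<Q(\psi_0)=0 .$$

So the first odd eigenvalue of $L_k$ in $L^2$ is negative. On odd functions, (8) also gives

$$L_k\ge\alpha(|D|-\rho)-(1-\alpha)\|\rho\|_\infty,\qquad\alpha=(1+k^2J_+)^{-1/2}.$$

The second odd eigenvalue of $|D|-\rho$ is positive by Lemma 3, and continuous in $p$. Hence the second odd eigenvalue of $L_k$ is positive for $k\le k_{\min}$, for some $k_{\min}>0$. There is thus no odd kernel for $0<k\le k_{\min}$.

*Step 2: $\log k(p)$ is Lipschitz.* Take $p_j\to p$ with $p_j\neq p$, and unit vectors $\psi_j\in\ker L(p_j)$. By the Fredholm property, a subsequence converges to a unit vector $\psi\in\ker L(p)$. We have $\langle(L(p_j)-L(p))\psi_j,\psi\rangle=0$. Dividing by $p_j-p$ and using (10) gives

$$2kk'\iint J\Phi^2=-k^2\iint(\partial_pJ)\Phi^2-\int(\partial_p\rho)\psi^2. \tag{12}$$

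Let $\phi=G_k^{-1}\psi'$ and $e=\langle G_k\phi,\phi\rangle$. Since $\phi'=-\rho\psi$, we have $e=\int\rho\psi^2$. By (3),

$$\|\psi\|_2^2+\|\phi'\|_2^2\le Ce .$$

By (8), $e\le\|\phi'\|_2\|\phi\|_2+Ck\|\phi\|_2^2$. Hence $e\le C(1+k)\|\phi\|_2^2$. The trace inequality gives

$$\|\phi\|_2^2\le2\|\Phi\|_2\|\Phi_v\|_2\le2\|\Phi\|_2\sqrt e .$$

Together these yield $\|\psi\|_2^2\le Ce\le C(1+k)^2\|\Phi\|_2^2$. By (12) and Step 1,

$$|k'|\le C(1+k)^2/k\le C'k .$$

*Step 3: continuation.* Suppose the maximal interval of continuation has an endpoint $p_1\in\mathcal P$. By Step 2, $k(p)$ has a finite positive limit there. Apply Lemma 7 to odd functions at the limit point. The product $\prod_i(k(p)-k_i(p))$ vanishes on one side of $p_1$. By analyticity one factor vanishes identically, and this continues $k$ past $p_1$. So $k$ is defined on all of $\mathcal P$.

*Step 4: multiplicity.* Let $\mathcal D=\{p:\dim\ker L(p)\ge2\}$. By Lemma 7, applied to both parities, $\mathcal D$ is locally a finite union of zero sets of analytic functions. Its set of accumulation points is therefore open and closed in $\mathcal P$. That set omits $p_0$, so it is empty. Every $p\notin\mathcal D$ is good. ∎

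## 6. Small waves are good

**Proposition 9.** *Every deep-water Stokes wave of sufficiently small nonzero amplitude on the branch is good.*

The proof shows that a double kernel splits. It uses only the highest harmonic at each order in the amplitude, a device also used in [BCMV, HC].

*Proof.* Parametrize the local analytic branch by the coefficient $\varepsilon$ of $e^{-iw}$ in $z'$. Normalize $z-w$ to have mean zero. With $\gamma=g/c^2=1+O(\varepsilon)$, on the surface we have

$$(|z'|^{-2})'+2\gamma\operatorname{Im}z'=0,\qquad
\rho=\gamma|z'|^2\operatorname{Re}z'+\operatorname{Im}\frac{z''}{z'} . \tag{13}$$

At $\varepsilon=0$, $L_k$ has symbol $n^2/\sqrt{n^2+k^2}-1$. For $k=\sqrt{12}$, its kernel is spanned by $\cos2u$ and $\sin2u$. Lemma 7 gives analytic functions $k_{\rm even}(\varepsilon)$ and $k_{\rm odd}(\varepsilon)$ through $\sqrt{12}$. It suffices to show that they are not identical.

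Suppose both equal $k(\varepsilon)$. The kernel is then two-dimensional and, by the Schur reduction, analytic in $\varepsilon$. In terms of $\phi=G_k^{-1}\psi'$, the kernel equation reads

$$\mathcal M\phi:=-(\phi'/\rho)'-G_{k(\varepsilon)}\phi=0 .$$

So there is a complex-valued solution $\phi(\varepsilon)$, analytic in $H^1$, whose $e^{2iu}$ coefficient is $1$ and whose $e^{-2iu}$ coefficient is $0$. We derive a contradiction.

*Step 1: highest harmonics of the wave.* Let $\mathcal A$ be the algebra of formal series $F=\sum_j\varepsilon^jF_j(u)$ in which $F_j$ is a trigonometric polynomial of degree at most $j$. Define

$$F^\sharp(\zeta)=\sum_j\big(\text{coefficient of }e^{-iju}\text{ in }F_j\big)\,\zeta^j .$$

The map $\sharp$ is an algebra homomorphism, and it turns $i\partial_u$ into $\zeta\partial_\zeta$.

The Taylor series $z'=1+\sum\varepsilon^jZ_j$ lies in $\mathcal A$. To see this, note that $Z_j$ contains only modes $e^{-inu}$ with $n\ge1$. By induction, order $j$ of (13) shows that $-(Z_j+\bar Z_j)'+2\operatorname{Im}Z_j$ has degree at most $j$. Its $e^{-inu}$ coefficient is $i(n-1)$ times that of $Z_j$. So $Z_j$ has degree at most $j$.

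Put $Z=(z')^\sharp$. Since $(\overline{z'})^\sharp=\gamma^\sharp=1$, equation (13) gives

$$\zeta Z_\zeta=Z^2(Z-1),\qquad \rho^\sharp=\tfrac12Z(Z+1)-\tfrac12Z(Z-1)=Z .$$

The unique formal solution with $Z=1+\zeta+\cdots$ is

$$Z=\frac1{1-T},\qquad\text{where }\zeta=Te^{-T}.$$

It follows that $(z-u)^\sharp=iT$ and $Z^{-1}\zeta\partial_\zeta=T\partial_T$.

*Step 2: an adapted basis.* Let $K_n(\varepsilon)=\sqrt{n^2+k(\varepsilon)^2}$. The function $e^{-inx+K_ny}$ solves $\Delta\Phi=k^2J\Phi$ exactly and decays at depth. Its surface trace $\phi_n$ therefore satisfies

$$G_k\phi_n=(in\,y_u+K_nx_u)\phi_n .$$

Thus $\phi_n$ and $\mathcal M\phi_n$ lie in $e^{-inu}\mathcal A$, and $\phi_n=e^{-inu}$ at $\varepsilon=0$.

The map $\sharp$ evaluates scalars at $\varepsilon=0$. So from here on write $K_n=\sqrt{n^2+12}$ and $r_n=(K_n-n)/2$. Using $(x-u)^\sharp=iT/2$ and $y^\sharp=T/2$, we find

$$\zeta^n(e^{inu}\phi_n)^\sharp=T^ne^{r_nT},\qquad (1-T)(in\,y_u+K_nx_u)^\sharp=K_n-r_nT .$$

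Consequently

$$(1-T)\,\zeta^n(e^{inu}\mathcal M\phi_n)^\sharp=\big[(T\partial_T)^2-K_n+r_nT\big]T^ne^{r_nT}=\sum_{l\ge n}M_{ln}T^l, \tag{14}$$

where

$$M_{ln}=\frac{r_n^{\,l-n}}{(l-n)!}\,(l^2+l-n-K_n).$$

*Step 3: expansion of the solution.* We claim that

$$\phi=\sum_{j=0}^4\varepsilon^j\sum_{|n+2|\le j}b_{j,n}\phi_n+O(\varepsilon^5),\qquad b_{0,-2}=1. \tag{15}$$

Suppose the terms of order below $j$ have been found, where $1\le j\le4$. Call their sum $P$, and write $\phi=P+\varepsilon^jF+O(\varepsilon^{j+1})$. Both $P$ and $\mathcal MP$ lie in $e^{2iu}\mathcal A$. Order $j$ of $\mathcal M\phi=0$ then shows that $\mathcal M|_{\varepsilon=0}F$ contains only modes $e^{-inu}$ with $|n+2|\le j$.

The symbol $n^2-K_n$ of $\mathcal M|_{\varepsilon=0}$ vanishes only at $n=\pm2$. So $F$ contains only those same modes, and possibly $n=2$. For $j<4$ the normalization of $\phi$ excludes $n=2$, and for $j=4$ it is allowed. Replacing each $e^{-inu}$ in $F$ by $\phi_n$ completes the induction.

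*Step 4: the obstruction.* Apply $e^{-2iu}\mathcal M$ to (15), and then apply $\sharp$. Only the terms with $j=n+2$ survive. Write $b_n=b_{n+2,n}$. By (14),

$$\sum_{n=-2}^{l}M_{ln}b_n=0\qquad(l=-1,0,1,2).$$

Note that $M_{22}=0$. Put $r=(1+\sqrt{13})/2$, so that $r^2=r+3$. Then $r_{-2}=3$, $r_{-1}=r$, $r_0=\sqrt3$ and $r_1=r-1$. The four equations are

$$\begin{pmatrix}
-6&2-2r&0&0\\
-9&-6&-2\sqrt3&0\\
0&3-2r&2\sqrt3-6&2-2r\\
\frac{27}2&3r&9-3\sqrt3&(r-1)(6-2r)
\end{pmatrix}
\begin{pmatrix}1\\b_{-1}\\b_0\\b_1\end{pmatrix}=0 .$$

The first three rows give

$$b_{-1}=-r,\qquad b_0=\tfrac{\sqrt3}2(2r-3),\qquad (r-1)b_1=\tfrac12(2r-3)(r+3-3\sqrt3).$$

The left side of the last equation then equals

$$(2r-3)\Big[3\sqrt3\,\big(r-\tfrac32\big)-r\Big].$$

This is positive, since $2.3<r<2.31$. That is the required contradiction. ∎

## 7. Proof of Theorem 1

Let $\mathcal E$ be the set of $s>0$ whose wave is not good. By Proposition 9, $\mathcal E$ is bounded away from $0$.

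Suppose $\mathcal E$ has a finite accumulation point, and let $s_*>0$ be the smallest one. A neighbourhood of $s_*$ can be parametrized as an analytic family. This family contains good waves, because $\mathcal E$ has no accumulation point to the left of $s_*$. By Proposition 8, $s_*$ is not an accumulation point, which is a contradiction.

Thus $\mathcal E\cap(0,S]$ is finite for every $S$. Lemma 6 gives part (a).

Since $\mu(s)\to\infty$, Theorem 2(b) provides an $S$ such that every wave with $s>S$ has a growing mode with $k=0$. Together with part (a), this proves part (b). ∎
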